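\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}

\newtheorem{thm}{Theorem}
\newtheorem{prp}{Proposition}
\newtheorem{lem}{Lemma}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\cN{\mathcal{N}}
\def\Id{\mathbf{I}}
\def\one{\mathbf{1}}
\def\eps{\varepsilon}
\def\bs{\beta_\star}
\def\Js{J_\star}
\def\st{s_\star}
\def\ts{\theta_\star}
\def\bmin{\beta_{\min}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title{The Sharp Threshold for Variable Selection\\ under the Identifiability Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study support recovery in a sparse linear model with Gaussian noise and an arbitrary fixed design, and prove that the orthogonal design is least favorable. In finite samples, the minimax probability of missing the sign pattern of an $s$-sparse vector is at most its value for an orthogonal design scaled by $\nu_{2s}$, the smallest singular value over $2s$ normalized columns. The resulting threshold for the smallest nonzero coefficient is
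$\sigma\big(\sqrt{2\log s}+\sqrt{2\log(p-s)}\big)/(\sqrt n\,\nu_{2s})$.
Exponential weights with a suitable prior reach it without knowing $s$, and require only the identifiability condition $\nu_{2s}>0$. A second procedure reaches it without knowing $s$ or $\sigma$, whatever the sample size. The constant cannot be improved for any value of $\nu_{2s}$, and best subset selection does not attain it.

\medskip\noindent{\bf Keywords:} Variable selection, sparse linear model, exponential weights, identifiability condition, least favorable prior, Gaussian comparison.
\end{abstract}

\section{Introduction}

We observe a response vector from the linear model
\begin{equation}\label{model}
y=X\bs+z,
\end{equation}
where $X\in\R^{n\times p}$ is a known design matrix with columns of norm $\sqrt n$, the coefficient vector $\bs\in\R^p$ is unknown, and $z\sim\cN(0,\sigma^2I_n)$. Let $\Js$ be the support of $\bs$, of size $\st$. Let $\ts=\sign(\bs)\in\{-1,0,1\}^p$ be its sign pattern, and let $\bmin=\min_{j\in\Js}|\beta_{\star,j}|$. The goal is to recover $\Js$, or better $\ts$, exactly. The design enters through
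\[
\nu_k=\min\big\{\|Xu\|/\sqrt n:\ \|u\|=1,\ u\text{ has at most $k$ nonzero entries}\big\}.
\]
Condition $\Id(k)$ means that $\nu_k>0$. The $s$-sparse vectors are all identifiable if and only if $\Id(2s)$ holds.

\citet[Theorem 2]{AL} proved that exponential weights recover the support under $\Id((2+\eps)\st)$. For $c\ge1$, their weights give $\Js$ mass at least $1-4p^{-c}$, with probability at least $1-2p^{-c}$, provided that
\begin{equation}\label{AL}
\bmin\ \ge\ \frac{\sigma}{\nu_{(2+\eps)\st}}\sqrt{\frac{(1+1/\eps)(207+45c)\log p}{n}}.
\end{equation}
They could take $\eps=0$ only when $\st$ is known. They assumed $\sigma$ known, and they raised the question of how sharp their bounds are.

For general designs, the results we know of identify the right order but not the constant. Best subset selection was analyzed by \citet{Wain}, \citet{Shen}, \citet{Guo} and \citet{Roy23}, and Bayesian selection by \citet{CSV}. \citet{GA} obtain the optimal order of the sample size for correlated Gaussian designs. \citet{RRZ} give explicit constants for $\ell_0$-penalties. \citet{ZLY} handle unknown sparsity under strong correlation, with conditions that involve models larger than $\st$ by a constant factor.

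Sharp constants are available for special designs. In the orthogonal case the threshold for $\sqrt n\,\bmin/\sigma$ is
\begin{equation}\label{ts}
t_s=\sqrt{2\log s}+\sqrt{2\log(p-s)},
\end{equation}
and exact minimax selectors are known \citep{BNST,BMNT}. \citet{Nd} reaches the orthogonal threshold adaptively when the restricted isometry constant and $s/p$ tend to zero. See also \citet{JJ} for sparse Gram matrices and \citet{Roy22} for independent Gaussian designs.

Our contribution is to show that the orthogonal threshold, divided by $\nu_{2s}$, is valid for every design.
\begin{itemize}\setlength{\itemsep}{0pt}
\item The minimax risk is bounded by the exact risk of the orthogonal model, with no constant lost (Theorem~\ref{thm:known}).
\item Exponential weights with a design-dependent prior need only $\Id(2\st)$ and $\sqrt n\,\nu_{2\st}\bmin/\sigma\ge t_{\st}+O(1)$, with $\st$ unknown (Theorem~\ref{thm:adapt}).
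\item The threshold is attained up to a factor $1+\eps$ with $\sigma$ unknown as well, with no relation imposed between $n$ and $p$ (Theorem~\ref{thm:var}).
\end{itemize}
The main tool is a comparison inequality for testing many convex hypotheses (Lemma~\ref{lem:comp}), proved by the Gaussian interpolation of \citet{Slep} and \citet{Kah}. For equally likely simple hypotheses, monotonicity of the error in the pairwise distances is a known consequence of the Kneser--Poulsen theorem of \citet{Csi}; see \citet{BKT}. What we add is that each point may be replaced by a convex set carrying an arbitrary prior. This removes the unknown magnitudes of the coefficients from the problem at no cost.

Section~\ref{sec:main} describes the procedure and states the results. Section~\ref{sec:comp} compares them with what penalized least squares can achieve, and Section~\ref{sec:disc} discusses their scope. The proofs are in Section~\ref{sec:proofs}.

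\section{Main results}\label{sec:main}

We take $\st\le p/2$ throughout, which $\Id(2\st)$ forces as soon as $p>n$. Norms are Euclidean. For $J\subset[p]$, $X_J$ is the submatrix with columns in $J$, $P_J$ is the orthogonal projection onto its span, $P_J^\perp=I_n-P_J$, and $\one_J$ is the indicator vector of $J$. The size of a sign pattern is the size of its support.

\subsection{Exponential weights}

A prior $\pi$ on coefficient vectors gives each sign pattern the weight
\begin{equation}\label{post}
\Pi(\theta)\ \propto\ \int_{\sign(\beta)=\theta}\exp\Big(-\frac{\|y-X\beta\|^2}{2\sigma^2}\Big)\,\pi(d\beta).
\end{equation}
We write $\Pi(J)$ for the total weight of the patterns with support $J$. The maximum a posteriori (MAP) estimate is the pattern of largest weight. Our priors are nearly least favorable in the sense of \citet{Wald}. They depend on $X$ but not on $y$, and they are supplied by Lemma~\ref{lem:prior}.

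\subsection{The orthogonal benchmark}

Let $\xi_1,\dots,\xi_p$ be independent standard normal variables. For $1\le s\le p/2$, define
\[
\psi_s(\tau)=\P\Big(\max_{j\le s}\xi_j+\max_{j>s}|\xi_j|\ge\tau\Big),\qquad
\psi_s^+(\tau)=\P\Big(\max_{j\le s}\xi_j+\max_{j>s}\xi_j\ge\tau\Big).
\]
If $\theta$ is a pattern of size $s$ and we observe $\tau\theta+\xi$, then $\psi_s(\tau)$ is the error probability of the rule that keeps the $s$ entries largest in absolute value, with their signs. Both functions drop from $1$ to $0$ in a bounded window around $t_s$.

\begin{lem}\label{lem:psi}
We have $\psi_s^+\le\psi_s\le2\psi_s^+$. There is a universal constant $C$ such that, for all $u\ge0$,
\[
\psi_s(u)\le s(p-s)e^{-u^2/4},\qquad \psi_s(t_s+u)\le2e^{-u^2/4},\qquad \psi_s^+(t_s-C-u)\ge1-e^{-u^2/4}.
\]
Moreover, $t_s$ increases with $s$ on $[1,p/2]$.
\end{lem}

\subsection{Support recovery}

\subsubsection{Known sparsity}

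Let $B(s,\rho)$ be the set of vectors with exactly $s$ nonzero entries, each at least $\rho$ in absolute value. Let $R_{\rm supp}$ and $R_{\rm sign}$ be the minimax probabilities of error over $B(s,\rho)$ in recovering $\Js$ and $\ts$, respectively. Define
\[
\kappa_s=\max_{J\ne K,\ |J|=|K|=s}\frac{\|X(\one_J-\one_K)\|}{\sqrt n\,\|\one_J-\one_K\|}.
\]

\begin{thm}\label{thm:known}
Let $1\le s\le p/2$ and $\rho>0$, and let $X$ satisfy $\Id(2s)$. Then
\begin{equation}\label{main}
\psi_s^+\Big(\frac{\sqrt n\,\kappa_s\,\rho}{\sigma}\Big)\ \le\ R_{\rm supp}\ \le\ R_{\rm sign}\ \le\ \psi_s\Big(\frac{\sqrt n\,\nu_{2s}\,\rho}{\sigma}\Big).
\end{equation}
The last inequality is an equality when $X^\top X=nI_p$. For every $\eta>0$ there is a prior whose MAP has error probability at most the right-hand side plus $\eta$, at every $\bs\in B(s,\rho)$.
\end{thm}

\subsubsection{Unknown sparsity}

Fix $\delta\in(0,1/4]$. Let $q_s$ be the smallest $q$ such that $\psi_r(q)\le\delta$ for all $1\le r\le s$, and set
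\[
\tau_s=\sqrt{q_s^2+8\log(1/\delta)}.
\]
By Lemma~\ref{lem:psi},
\begin{equation}\label{tau}
\tau_s\le t_s+6\sqrt{\log(1/\delta)}\qquad\text{and}\qquad\tau_s^2\le8\log p+12\log(1/\delta).
\end{equation}
The next result also holds with a design constant attached to the true support, which ignores collinearity among irrelevant variables. With $\sigma_{\min}(A)=\min_{\|u\|=1}\|Au\|$, let
\begin{equation}\label{omega}
\mu(J)=\min_{K\ne J,\ |K|\le|J|}\frac{\sigma_{\min}(P_K^\perp X_{J\setminus K})}{\sqrt n},\qquad
\omega(J)=\max\Big\{\nu_{2|J|},\ \frac{\mu(J)}{\sqrt2}\Big\}.
\end{equation}

\begin{thm}\label{thm:adapt}
For every design $X$ there is a prior, depending only on $X$, $\sigma$ and $\delta$, such that
\[
\E\big(1-\Pi(\ts)\big)^2\le5\delta
\]
whenever $\bs=0$, or $\Id(2\st)$ holds and
\begin{equation}\label{betamin}
\bmin\ \ge\ \frac{\sigma\,\tau_{\st}}{\sqrt n\,\nu_{2\st}}.
\end{equation}
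In particular, the MAP equals $\ts$ with probability at least $1-20\delta$. The same is true with $\Id(2\st)$ replaced by $\omega(\Js)>0$ and $\nu_{2\st}$ replaced by $\omega(\Js)$.
\end{thm}

By \eqref{tau}, the MAP is consistent, for a suitable $\delta\to0$, as soon as $\sqrt n\,\nu_{2\st}\bmin/\sigma$ exceeds $t_{\st}$ by a prescribed amount tending to infinity. Not knowing $\st$ therefore costs only a bounded shift of the threshold.

To compare with \eqref{AL}, take $\delta=p^{-3c}$ with $c\ge1$ and apply Markov's inequality. Then $\Pi(\Js)\ge1-4p^{-c}$ with probability at least $1-p^{-c}$, provided that
\[
\bmin\ \ge\ \frac{\sigma}{\nu_{2\st}}\sqrt{\frac{(8+36c)\log p}{n}}.
\]
This is weaker than \eqref{AL} for every $c$ and $\eps$. When the MAP is correct, least squares on its support is the oracle estimator, so the oracle's estimation bounds also hold under $\Id(2\st)$.

\subsubsection{Unknown sparsity and variance}

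When $\st\log p$ is large compared with $n$, ignorance of $\sigma$ changes the minimax rates of testing and prediction \citep{Ver}. It does not change the present threshold.

\begin{thm}\label{thm:var}
For every $\eps>0$ there is a selector $\widetilde\theta$, a function of $y$, $X$ and $\eps$ only, such that $\P(\widetilde\theta\ne\ts)\to0$ as $p\to\infty$. The convergence is uniform over $n$, $X$, $\sigma>0$, and all $\bs$ such that $\bs=0$, or $\Id(2\st)$ holds and
\[
\bmin\ \ge\ (1+\eps)\frac{\sigma\,t_{\st}}{\sqrt n\,\nu_{2\st}}.
\]
\end{thm}

\subsubsection{Example: equicorrelated designs}\label{sec:ex}

Let $\nu\in(0,1]$ and $X^\top X/n=\nu^2I_p+(1-\nu^2)\one\one^\top$. Then $\nu_{2s}=\kappa_s=\nu$, so the two sides of \eqref{main} are within a factor $2$ of each other. If $\sqrt n\,\nu\rho/\sigma-t_s\to-\infty$, then $R_{\rm supp}\to1$, even with $s$ and $\sigma$ known. Thus $t_s/\nu_{2s}$ is the right threshold for every value of $\nu_{2s}$.

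This design needs $n\ge p$. For a high-dimensional version, let $G$ be an $(n-1)\times p$ matrix of independent random signs, and stack $\nu\sqrt{n/(n-1)}\,G$ on top of the row $\sqrt{n(1-\nu^2)}\,\one^\top$. The columns have norm $\sqrt n$. If $s\log(ep/s)=o(n)$, then with probability tending to one the restricted isometry constant of order $2s$ of $G/\sqrt{n-1}$ is $o(1)$ \citep{BDDW}. Both $\nu_{2s}$ and $\kappa_s$ are then $(1+o(1))\nu$, and the leading constant is again sharp.

\section{Comparison with penalized least squares}\label{sec:comp}

The weights used by \citet{AL} are
\[
\Pi_\lambda(J)\ \propto\ \binom p{|J|}^{-1}\exp\Big(-\lambda|J|-\frac{\|P_J^\perp y\|^2}{2\sigma^2}\Big),\qquad|J|\le\bar s,
\]
with $\lambda\ge0$ of order $\log p$. A finer analysis of these weights could neither remove $\eps$ from \eqref{AL} nor give the sharp constant.

\begin{prp}\label{prp:neg}
(i) Let $s\to\infty$, with $2s<n\le p$, $\bar s>s$ and $\lambda+\log p=o(\sqrt s)$. There are designs satisfying $\Id(2s)$, and sets $K\ne[s]$, such that for $\bs=\rho\one_{[s]}$ we have $\P(\Pi_\lambda(K)>\Pi_\lambda(\Js))\to1/2$, however large $\rho$ is.

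(ii) Let $0<b<\sqrt2$ and $n=p\to\infty$. There are designs satisfying $\Id(2)$, and vectors with $\st=1$ and $\bmin=b\,\sigma t_1/(\sqrt n\,\nu_2)$, such that with probability tending to one some wrong variable has a smaller residual sum of squares than the true one.
\end{prp}

Part (ii) applies to every method that ranks models of equal size by their residuals. This includes best subset selection with $\st$ known, $\ell_0$-penalization, and the maximizer of $\Pi_\lambda$.

The recent beta-min conditions for these methods are stated in terms of $\mu(\Js)$ rather than $\nu_{2\st}$. \citet{Guo} require $\sqrt n\,\mu(\Js)\bmin/\sigma\ge C\sqrt{\log p}$, with $\st$ known and $C>4$ unspecified. The condition of \citet{RRZ} requires this quantity to exceed $\sqrt6\,t_{\st}$, with $\mu$ replaced by a minimum over all candidate models. Theorem~\ref{thm:adapt} requires $\sqrt2\,t_{\st}+O(1)$, and involves no model larger than $\st$. The factor $\sqrt2$ cannot be lowered in general: in the equicorrelated design with $s=1$, we have $\mu=\nu\sqrt{2-\nu^2}$, and $\nu$ may be arbitrarily small.

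\section{Discussion}\label{sec:disc}

The results determine the best guarantee that can be given in terms of $\nu_{2s}$ and $p$. A particular design may be easier when $\kappa_s$ exceeds $\nu_{2s}$, and we do not claim a matching lower bound when $n<p$ and $s\log(ep/s)$ is not $o(n)$. The margin conditions of \citet{Shen} and \citet{Guo} depend on all the entries of $\bs$ and define nonconvex classes, so our method does not give their sharp constants. The proofs use the normality of the noise.

The priors come from a variational principle and are not explicit. Our results are therefore statistical and not algorithmic; see \citet{GA} for computational barriers under dependence.

\section{Proofs}\label{sec:proofs}

For a pattern $\theta$ and $\rho>0$, the \emph{cell} $B_\theta(\rho)$ is the set of $\beta$ with $\sign(\beta)=\theta$ whose nonzero entries are at least $\rho$ in absolute value. The cell of the zero pattern is $\{0\}$. Cells and their images under $X$ are polyhedra, hence closed and convex. The lemmas are proved in Section~\ref{sec:aux}.

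\subsection{Proof of Theorem~\ref{thm:known}}

\begin{lem}\label{lem:comp}
Let $C_1,\dots,C_N\subset\R^n$ be closed convex sets and let $a_1,\dots,a_N\in\R^m$. Assume that
\[
\|x-x'\|\ge\|a_i-a_j\|\qquad\text{for all }i\ne j,\ x\in C_i,\ x'\in C_j.
\]
Let $(I,x)$ be a random pair with $x\in C_I$, of arbitrary law, and let $g\in\R^n$ and $h\in\R^m$ be standard normal vectors independent of it. Then the smallest probability of error in guessing $I$ from $x+g$ is at most the smallest probability of error in guessing $I$ from $a_I+h$.
\end{lem}

The next lemma turns a bound on all Bayes risks into a uniform bound for one prior. We consider two losses. The first is the indicator of a wrong pattern, whose Bayes rule is the MAP. The second is the quadratic loss $\sum_\theta(A(\theta)-1_{\{\theta=\ts\}})^2$ of a probability vector $A$, whose Bayes rule is $\Pi$.

\begin{lem}\label{lem:prior}
Let $\Theta$ be a union of cells, at most one for each pattern, whose images under $X$ are disjoint. Suppose that, for one of the two losses, every prior on $\Theta$ has Bayes risk at most $R$. Then for every $\eta>0$ there is a prior on $\Theta$ whose Bayes rule has risk at most $R+\eta$ at every point of $\Theta$.
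\end{lem}

Let $\tau=\sqrt n\,\nu_{2s}\rho/\sigma$. Take $\beta\in B_\theta(\rho)$ and $\beta'\in B_{\theta'}(\rho)$, with both patterns of size $s$. Then $|\beta_j-\beta_j'|\ge\rho|\theta_j-\theta_j'|$ for every $j$, and $\beta-\beta'$ has at most $2s$ nonzero entries. Hence
\[
\|X\beta-X\beta'\|/\sigma\ \ge\ \|\tau\theta-\tau\theta'\|.
\]
Apply Lemma~\ref{lem:comp} with $C_\theta=XB_\theta(\rho)/\sigma$ and $a_\theta=\tau\theta$. In the model $\tau\theta+\xi$ there is a rule with error probability $\psi_s(\tau)$ for every $\theta$. So every prior on $B(s,\rho)$ has Bayes error at most $\psi_s(\tau)$. Lemma~\ref{lem:prior} gives the statement on the MAP, and letting $\eta\to0$ gives the upper bound. If $X^\top X=nI_p$, the rule that defines $\psi_s$ is Bayes for the uniform prior on the vectors $\rho\theta$, which gives equality.

For the lower bound, let $\bs=\rho\one_J$ with $J$ uniform among the sets of size $s$, and let $\tau'=\sqrt n\,\kappa_s\rho/\sigma$. Apply Lemma~\ref{lem:comp} with $C_J=\{\tau'\one_J\}$ and $a_J=\rho X\one_J/\sigma$. The Bayes error in \eqref{model} is at least the Bayes error for the observation $\tau'\one_J+\xi$. There the Bayes rule keeps the $s$ largest entries, and its error is $\psi_s^+(\tau')$. \qed

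\subsection{Proof of Theorem~\ref{thm:adapt}}

In this proof, $\omega(J)$ may be read either as in \eqref{omega} or as $\nu_{2|J|}$. A pattern is \emph{admissible} if it is zero, or if its support $J$ satisfies $|J|\le p/2$ and $\omega(J)>0$.

\begin{lem}\label{lem:sep}
Given positive numbers $b_s$, attach to each admissible pattern with support $J$ the cell with $\rho=\rho_J:=b_{|J|}/(\sqrt n\,\omega(J))$. Let $\beta,\beta'$ lie in the cells of distinct patterns $\theta,\theta'$ of sizes $s\le s'$, and let $k$ be the number of coordinates where $\theta$ and $\theta'$ differ. Then
\begin{align}
\|X\beta-X\beta'\|^2&\ge b_{s'}^2\max\{s'-s,\ k/2\},\label{sep1}\\
\|X\beta-X\beta'\|^2&\ge b_s^2\,\|\theta-\theta'\|^2\qquad\text{if }s=s'.\label{sep2}
\end{align}
\end{lem}

We compare two patterns by a \emph{duel}. The images of their cells are convex sets at some distance $d>0$, so there is a hyperplane with the two sets on opposite sides, each at distance at least $d/2$. Fix one such hyperplane for each pair. The winner is the pattern on whose side the observation falls. The true pattern can fail to win only if the component of the noise along the unit normal is at least $d/2$. Such tests, and tournaments built from them, are classical \citep{Bir,GJN}.

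Take $b_s=\sigma\tau_s$, and let $\Theta$ be the union of the cells. It contains every $\bs$ covered by the theorem. Fix any prior on $\Theta$. We construct a randomized selector with Bayes error at most $7\delta/3$. It splits the information in $y$ by adding artificial noise, as in \citet{RY}.

Let $Z$ be an independent standard Brownian bridge in $\R^n$, and set $Y_r=ry+\sigma Z_r$ for $r\in[0,1]$. Given $\bs$, we have $Y_r=rX\bs+\sigma W_r$ with $W$ a standard Brownian motion. Let $r_0=0$ and $r_s=q_s^2/\tau_s^2$ for $s\ge1$. These times are nondecreasing in $s$, because $q_s$ is.

For each size $s$ with positive prior mass, let $\widehat\theta_s$ be the Bayes estimate based on $Y_{r_s}$ for the prior conditioned on size $s$, with $\widehat\theta_0=0$. For $s\ge1$, the vector $Y_{r_s}/(\sigma\sqrt{r_s})$ has mean $\sqrt{r_s}X\bs/\sigma$ and identity covariance. By \eqref{sep2}, we may apply Lemma~\ref{lem:comp} with $a_\theta=\sqrt{r_s}\,\tau_s\theta=q_s\theta$. Therefore
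\[
\P(\widehat\theta_{s}\ne\ts\mid\st=s)\le\psi_s(q_s)\le\delta.
\]

For $s<s'$, let $\widehat\theta_s$ and $\widehat\theta_{s'}$ duel on the observation $(Y_1-Y_{r_{s'}})/(1-r_{s'})$. Given $\bs$, this observation is independent of both candidates. Its mean is $X\bs$, and its variance in each direction is
\[
\frac{\sigma^2}{1-r_{s'}}=\frac{\sigma^2\tau_{s'}^2}{8\log(1/\delta)}.
\]
By \eqref{sep1}, the two cells have images at squared distance at least $\sigma^2\tau_{s'}^2(s'-s)$. If one of the two candidates is $\ts$, the bound $\P(\xi_1\ge u)\le e^{-u^2/2}/2$ shows that it fails to win with probability at most $\delta^{s'-s}/2$.

Output the candidate that wins all its duels, if there is one. For each $j\ge1$ there are at most two opponents whose size differs from $\st$ by $j$. The Bayes error is therefore at most
\[
\delta+\sum_{j\ge1}\delta^j\le7\delta/3.
\]
The point mass at this selector has Bayes quadratic risk at most $14\delta/3$. As the prior was arbitrary, Lemma~\ref{lem:prior} with $\eta=\delta/3$ gives a prior for which $\Pi$ has quadratic risk at most $5\delta$ on all of $\Theta$. The quadratic loss is at least $(1-\Pi(\ts))^2$. Finally, the MAP can be wrong only if $\Pi(\ts)\le1/2$. \qed

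\subsection{Proof of Theorem~\ref{thm:var}}

Here $\omega(J)=\nu_{2|J|}$, so admissible patterns have size at most $n/2$. We take $p$ large, so that $t_s^2\ge\log p$ for all $s$. The constants $c,C>0$ depend only on $\eps$. Let $m=(\log p)^{1/10}$. We use different selectors for $n>m$ and $n\le m$.

\subsubsection{The case $n>m$}

Now $n\to\infty$ and $\log p\le n^{10}$. Fix $a\in(0,1)$ with $\sqrt{1+a^2}<1+\eps$, and let $\ell=\log\min(n,p)$. Let $D_v$ be the MAP of Theorem~\ref{thm:adapt} for noise variance $v$ and $\delta=1/\log p$. Its values are admissible patterns. For $|J|\le n/2$, put $V(J)=\|P_J^\perp y\|^2/(n-|J|)$.

Let $w$ range over the integer powers of $\exp(1/(\ell\sqrt n))$. For given $w$, put $\alpha=a^2w$, let $e\sim\cN(0,\alpha I_n)$ be independent of $y$, and set
\[
y'=y+e,\qquad\theta_w'=D_{w+\alpha}(y').
\]
If some pattern has conditional probability greater than $1/2$, given $y$, of being equal to $\theta_w'$, call it $\theta_w$. It is a function of $y$ alone. We \emph{retain} $w$ if $\theta_w$ exists and its support $J$ satisfies
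\begin{align}
&|\log(V(J)/w)|\le\ell/\sqrt n,\label{A}\\
&V(K)\ge V(J)\big(1-|J\triangle K|(\log p)^2/n\big)\quad\text{for all }|K|\le n/2.\label{B}
\end{align}
Let $w_0$ be the smallest retained value. The \emph{finalists} are the patterns $\theta_w$ with $w$ retained and $w\le10^4w_0$. Distinct finalists duel on $y$, using the cells of Lemma~\ref{lem:sep} with $b_s=t_s\sqrt{w_0}/2$. The hyperplanes are chosen for $w_0=1$ and then dilated, so their normals are not random. The output $\widetilde\theta$ is the finalist that wins all its duels, or $0$ if there is none.

We use two facts. First, for any event $E$ determined by $y$ on which $\theta_w$ exists,
\begin{equation}\label{half}
\P(E)\le2\,\P(E,\ \theta_w'=\theta_w).
\end{equation}
Second, with $\gamma=\alpha/(\sigma^2+\alpha)$, the centered Gaussian vector $e'=e-\gamma(z+e)$ is independent of $y'$ and has covariance at most $\alpha I_n$. So $e$ is independent of $\theta_w$, and $e'$ is independent of $\theta_w'$.

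\medskip\noindent{\it Step 1: the true pattern is retained.}
Let $w_\star$ be the grid point nearest to $\sigma^2$ on the logarithmic scale. For $w=w_\star$, the noise variance $\sigma^2+\alpha$ of $y'$ and the nominal variance $w_\star+\alpha$ have ratio $1+O(1/(\ell\sqrt n))$. The corresponding normal laws on $\R^n$ are within $O(1/\ell)$ in total variation. By \eqref{tau} and the choice of $a$, condition \eqref{betamin} holds at the nominal variance. Hence $\P(\theta_{w_\star}'\ne\ts)\to0$. By Markov's inequality, $\theta_{w_\star}=\ts$ with probability tending to one.

Since $(n-\st)V(\Js)/\sigma^2\sim\chi^2_{n-\st}$ and $\ell\to\infty$, \eqref{A} holds for $\Js$ and $w_\star$ with probability tending to one. Next, $\|(P_{K\cup\Js}-P_{\Js})z\|^2/\sigma^2$ is chi-square with at most $|K\setminus\Js|$ degrees of freedom, and it depends on $K$ only through $K\setminus\Js$. By a union bound, with probability tending to one it is at most $C|K\setminus\Js|\log p$ for all $K$. Then
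\[
(n-|K|)V(K)\ \ge\ \|P_{K\cup\Js}^\perp z\|^2\ \ge\ (n-\st)V(\Js)-C\sigma^2|K\setminus\Js|\log p.
\]
As $n-\st\ge n-|K|-|\Js\setminus K|$ and $n-|K|\ge n/2$, \eqref{B} follows.

\medskip\noindent{\it Step 2: no $w\le\sigma^2/3600$ is retained.}
If $w$ is retained, \eqref{A} gives $\|P_J^\perp y\|^2\le2nw$. We have $\P(\chi^2_d\le u)\le(eu/d)^{d/2}$ for $u\le d$, and a noncentral chi-square is stochastically larger than a central one. A union bound over $J$ shows that some $w\le\sigma^2p^{-4}$ is retained with probability at most $(p+1)^{n/2}(11p^{-4})^{n/4}\to0$.

The interval $[\sigma^2p^{-4},\sigma^2/3600]$ contains $O(\ell\sqrt n\log p)=\exp(o(n))$ grid points. So it suffices to show that each is retained with probability at most $C\exp(-cn)$. Fix one. Let $Q$ and $Q'$ be the projections $P_J^\perp$ for the supports of $\theta_w$ and $\theta_w'$. When $\theta_w'=\theta_w$, we expand $\ip e{Qy'}$ using $y'=y+e$, and again using $e=e'+\gamma(z+e)$. This gives
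\begin{equation}\label{ident}
\|Qe\|^2=-\ip e{Qy}+\ip{e'}{Q'y'}+\gamma\ip{z+e}{Qy'}.
\end{equation}
Suppose that $w$ is retained and $\theta_w'=\theta_w$. Outside an event of probability $C\exp(-cn)$, the following bounds hold.
\begin{itemize}\setlength{\itemsep}{0pt}
\item $\|Qe\|^2\ge\alpha n/4$, because $Q$ has rank at least $n/2$ and is independent of $e$.
\item $\|e\|^2\le2nw$ and $\|z+e\|\le2\sigma\sqrt n$. In particular, $\|Qy\|$ and $\|Q'y'\|$ are at most $3\sqrt{nw}$.
\item The first two terms on the right of \eqref{ident} are each at most $\alpha n/20$. Indeed, given $y$ and given $y'$ respectively, they are centered normal with variances at most $\alpha\|Qy\|^2$ and $\alpha\|Q'y'\|^2$, and these are at most $9\alpha^2n/a^2$ on the event considered.
\end{itemize}
The last term of \eqref{ident} is then at most $(\alpha/\sigma^2)\cdot6\sigma n\sqrt w\le\alpha n/10$. This contradicts \eqref{ident}, since $1/4>1/20+1/20+1/10$. We conclude with \eqref{half}.

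\medskip\noindent{\it Step 3: the true pattern wins.}
On the events of Steps 1 and 2, $\sigma^2/3600<w_0\le w_\star\le2\sigma^2$. So $\ts$ is a finalist, $\bs$ lies in its cell, and every finalist comes from some $w$ in the interval $[\sigma^2/3600,\ 2\cdot10^4\sigma^2]$.

Consider a finalist $\theta_w$, with support $J$, that differs from $\ts$ in $k\ge1$ coordinates. We claim that
\begin{equation}\label{near}
|\log(w/w_\star)|\le Ck(\log p)^2/\sqrt n.
\end{equation}
Let $x=k(\log p)^2/n$. If $x>1/2$, the claim holds because $|\log(w/w_\star)|\le C$. If $x\le1/2$, apply \eqref{B} to both $J$ and $\Js$ to get $|\log(V(J)/V(\Js))|\le2x$, and then apply \eqref{A} to both. The grid points satisfying \eqref{near} form a nonrandom set of at most $Ck(\log p)^3$ elements.

By \eqref{sep1}, $\ts$ can fail to beat $\theta_w$ only if $\ip{u(\theta_w)}z\ge c\sigma\sqrt{k\log p}$, where $u(\theta)$ is the unit normal in the duel of $\ts$ against $\theta$. Fix $w$ in the interval above, so that $c\le\alpha/\sigma^2\le C$. We have $\alpha z=\sigma^2e-(\sigma^2+\alpha)e'$. When $\theta_w'=\theta_w$, this gives
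\[
\alpha\ip{u(\theta_w)}z=\sigma^2\ip{u(\theta_w)}e-(\sigma^2+\alpha)\ip{u(\theta_w')}{e'}.
\]
By independence, each inner product on the right is conditionally centered normal with variance at most $\alpha$. With \eqref{half}, we get
\[
\P\big(\ip{u(\theta_w)}z\ge c\sigma\sqrt{k\log p}\big)\le Cp^{-c'k}
\]
for some $c'>0$ depending only on $\eps$. Summing over $w$ and $k$, the probability that $\ts$ fails to win some duel is at most $o(1)+C\sum_{k\ge1}k(\log p)^3p^{-c'k}\to0$.

\subsubsection{The case $n\le m$}

For a nonempty admissible support $J$, let $\widehat\beta_J$ be the least squares vector on $J$, and define
\[
r_J=\sqrt n\,\nu_{2|J|}\min_{j\in J}|\widehat\beta_{J,j}|,\qquad T_J(\eta)=\{y:\ \|P_J^\perp y\|<\eta\,r_J\}.
\]
Note that $r_J$ depends on $y$ only through $P_Jy$. If $K\ne J$ and $|K|\le|J|$, then $P_Jy$ is at distance at least $r_J$ from the span of $X_K$. It follows that, for $\eta\le1/2$, the sets $T_J(\eta)$ with $|J|$ fixed are disjoint. Indeed, a common point of $T_J(\eta)$ and $T_K(\eta)$, with $r_J\ge r_K$, would give $r_J\le\|P_Jy-P_Ky\|<2\eta r_J$.

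Take $\eta=2m^{-4}$. The selector outputs $\sign(\widehat\beta_J)$ for the largest $J$ with $y\in T_J(\eta)$, and $0$ if there is none. We work on the event $\|z\|\le\sigma m$, which has probability at least $1-1/m$. If $\st\ge1$, then $t_{\st}\ge m^5$ and $\sqrt n\,\nu_{2\st}\|\widehat\beta_{\Js}-\bs\|\le\sigma m$. So $\widehat\beta_{\Js}$ has the right signs, $r_{\Js}\ge\sigma(m^5-m)$, and $y\in T_{\Js}(\eta)$. It remains to exclude larger supports.

Fix $s>\st$. For $|J|=s$, let $E_J$ be the set of $y\in T_J(\eta)$ with $\|y-X\bs\|\le\sigma m$. On $E_J$ we have $r_J\le\|P_Jy-X\bs\|\le\sigma m+\eta r_J$, so $r_J\le2\sigma m$. The linear map
\[
y\mapsto P_Jy+(m^2/2)P_J^\perp y
\]
sends $E_J$ into $T_J(m^{-2})$ and has Jacobian at least $m^2/2$. It moves each point of $E_J$ by at most $2\sigma/m$, which reduces the density of $\cN(X\bs,\sigma^2I_n)$ by a factor of at most $\exp(4)$. The images are disjoint, so $\sum_{|J|=s}\P(y\in E_J)\le C/m^2$. There are at most $n\le m$ sizes, so the total error probability is $O(1/m)$. \qed

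\subsection{Proof of Proposition~\ref{prp:neg}}

We take $\sigma=1$.

(i) Let the first $2s+1$ columns be the vertices of a regular simplex centered at the origin, and choose the other columns in general position. Then $\Id(2s)$ holds. Let $K=\{s+1,\dots,2s+1\}$. The simplex columns sum to zero, so $X\bs$ lies in the span of $X_K$. The differences of columns within $\Js$, the differences within $K$, and the vector $X\bs$ span three mutually orthogonal spaces, of dimensions $s-1$, $s$ and $1$. Hence $\|P_{\Js}^\perp y\|^2-\|P_K^\perp y\|^2$ is the difference of independent $\chi_s^2$ and $\chi_{s-1}^2$ variables. We have $\Pi_\lambda(K)>\Pi_\lambda(\Js)$ exactly when this difference exceeds $2\lambda+2\log\frac{p-s}{s+1}=o(\sqrt s)$. The central limit theorem gives the claim.

(ii) Choose $\phi\in(0,\pi/2)$ with $b^2<1+\cos\phi$. With $(e_j)$ the standard basis, let $X_1=\sqrt n\,e_1$ and $X_j=\sqrt n\,(e_1\cos\phi+e_j\sin\phi)$ for $j\ge2$. Then $\nu_2^2=1-\cos\phi$. Take $\Js=\{1\}$ and $X\bs=Le_1$, with $L=bt_1/\nu_2$. The best single variable maximizes $|\ip{X_j}y|/\sqrt n$. This equals $L+O_P(1)$ for $j=1$, while its maximum over $j\ge2$ is at least $L\cos\phi+t_1\sin\phi-O_P(1)$. The second quantity exceeds the first by $t_1\nu_2(\sqrt{1+\cos\phi}-b)-O_P(1)\to\infty$. \qed

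\subsection{Proofs of auxiliary results}\label{sec:aux}

\subsubsection{Proof of Lemma~\ref{lem:psi}}

The inequalities between $\psi_s$ and $\psi_s^+$ follow from symmetry. The first displayed bound is a union bound over the events $\xi_j\pm\xi_k\ge u$, for $j\le s<k$. The variable $\max_{j\le s}\xi_j+\max_{j>s}\xi_j$ is a $\sqrt2$-Lipschitz function of $\xi$, and its mean lies in $[t_s-C,t_s]$ by the standard bounds on the expected maximum of independent normal variables. Gaussian concentration gives the other two bounds. Finally, $s\mapsto t_s$ is concave on $[1,p-1]$ and symmetric about $p/2$. \qed

\subsubsection{Proof of Lemma~\ref{lem:comp}}

Both error probabilities are continuous in total variation with respect to the law of $(I,x)$. So we may assume that $x$ is bounded, and we discard the indices of probability zero. Let $\pi_i(A)=\P(I=i,\,x\in A)$, and take $g$ and $h$ independent. For $t\in[0,1]$, define
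\begin{gather*}
\Lambda_i(x)=\exp\Big(\sqrt t\,\ip gx-\tfrac t2\|x\|^2+\sqrt{1-t}\,\ip h{a_i}-\tfrac{1-t}2\|a_i\|^2\Big),\\
L_i=\int\Lambda_i(x)\,\pi_i(dx),\qquad m_i=\frac1{L_i}\int x\,\Lambda_i(x)\,\pi_i(dx).
\end{gather*}
The best probability of a correct guess from $x+g$ is $\E\max_iL_i$ at $t=1$. From $a_I+h$, it is $\E\max_iL_i$ at $t=0$. Since $C_i$ is closed and convex, $m_i\in C_i$.

For $k\ge2$, let $F(w)=(\sum_iw_i^k)^{1/k}$ on $(0,\infty)^N$. Write $F_i$ and $F_{ij}$ for its partial derivatives at $L=(L_1,\dots,L_N)$, and put $A_{ij}=F_{ij}L_iL_j$. For $i\ne j$,
\[
A_{ij}=-(k-1)L_i^kL_j^kF(L)^{1-2k}\le0.
\]
Also $\sum_jA_{ij}=0$, because $F$ is homogeneous of degree one. We have $0\le F_i\le1$ and $|A_{ij}|\le k\sum_lL_l$, which justifies the differentiation and the integration by parts below.

For $0<t<1$,
\[
\frac d{dt}\E F(L)=\frac12\sum_i\E\Big[F_i\int\Big(\frac{\ip gx}{\sqrt t}-\|x\|^2-\frac{\ip h{a_i}}{\sqrt{1-t}}+\|a_i\|^2\Big)\Lambda_i(x)\,\pi_i(dx)\Big].
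\]
We integrate by parts in $g$ and in $h$. When the derivative falls on $\Lambda_i$, it cancels the terms $-\|x\|^2$ and $\|a_i\|^2$. When it falls on $F_i$, we use $\nabla_gL_j=\sqrt t\,L_jm_j$ and $\nabla_hL_j=\sqrt{1-t}\,L_ja_j$. Thus
\begin{align*}
\frac d{dt}\E F(L)&=\frac12\sum_{i,j}\E\big[A_{ij}\big(\ip{m_i}{m_j}-\ip{a_i}{a_j}\big)\big]\\
&=-\frac14\sum_{i\ne j}\E\big[A_{ij}\big(\|m_i-m_j\|^2-\|a_i-a_j\|^2\big)\big]\ \ge\ 0.
\end{align*}
The second equality holds because $A$ is symmetric with zero row sums. The inequality holds because $m_i\in C_i$ and $m_j\in C_j$. So $\E F(L)$ is at least as large at $t=1$ as at $t=0$. Let $k\to\infty$. \qed

\subsubsection{Proof of Lemma~\ref{lem:prior}}

The priors on $\Theta$ form a complete metric space for the total variation distance $d$. The Bayes risk $r(\pi)$ is bounded and Lipschitz on it. Ekeland's variational principle \citep{Eke} states that, for such a function and any $\eta>0$, there is a point $\pi$ with
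\[
r(\pi')\le r(\pi)+\eta\,d(\pi,\pi')\qquad\text{for all }\pi'.
\]
Fix $\beta\in\Theta$. For $u\in(0,1)$, let $\pi_u$ be the mixture of $\pi$, with weight $1-u$, and the point mass at $\beta$, with weight $u$. Let $r_u(\beta)$ be the risk at $\beta$ of the Bayes rule of $\pi_u$. The average risk of that rule under $\pi$ is at least $r(\pi)$, so
\[
(1-u)\,r(\pi)+u\,r_u(\beta)\ \le\ r(\pi_u)\ \le\ r(\pi)+\eta u.
\]
Hence $r_u(\beta)\le R+\eta$.

As $u\to0$, the weights \eqref{post} for $\pi_u$ converge to those for $\pi$, at every $y$. For the quadratic loss, bounded convergence ends the proof. For the other loss, it suffices in addition that the MAP for $\pi$ be almost everywhere unique. The integrals in \eqref{post} are real analytic in $y$. Two of them that are not zero cannot coincide identically, since they are Gaussian convolutions of measures carried by disjoint sets. Ties at the maximum therefore occur on a null set. \qed

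\subsubsection{Proof of Lemma~\ref{lem:sep}}

Let $J$ and $J'$ be the supports of $\theta$ and $\theta'$. Put $M=\{j\in J':\theta_j\ne\theta_j'\}$ and $K=(J\cup J')\setminus M$. We have $|M|\ge|J'\setminus J|\ge s'-s$. The patterns differ on $M$ and on $J\setminus J'$, and $|J\setminus J'|\le|J'\setminus J|$, so also $|M|\ge k/2$.

The vector $\Delta=\beta-\beta'$ is supported on $M\cup K$ and has at most $2s'$ nonzero entries. Moreover, $K\subset J$ and $J'\setminus K=M$. Therefore
\begin{equation}\label{two}
\|X\Delta\|\ge\sqrt n\,\nu_{2s'}\|\Delta\|,\qquad\|X\Delta\|\ge\|P_K^\perp X_M\Delta_M\|\ge\sqrt n\,\mu(J')\,\|\Delta_M\|.
\end{equation}
Since $|\Delta_j|\ge\rho_{J'}$ on $M$, \eqref{sep1} follows.

If $s=s'$, we may assume by symmetry that $\rho_{J'}\le\rho_J$. Then $|\Delta_j|\ge\rho_{J'}|\theta_j-\theta_j'|$ for all $j$. Since $|J\setminus J'|=|J'\setminus J|$, the set $M$ carries at least half of $\|\theta-\theta'\|^2$. So $\|\Delta\|\ge\rho_{J'}\|\theta-\theta'\|$ and $\|\Delta_M\|\ge\rho_{J'}\|\theta-\theta'\|/\sqrt2$. With \eqref{two}, this gives \eqref{sep2}. \qed

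\end{document}
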